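\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\hh}{\mathbf{h}}
\newcommand{\vv}{\mathbf{v}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\df}{def}

\begin{document}

\title[Chaos in 3D Navier-Stokes with finitely many modes]{Chaos in the three-dimensional stochastic Navier-Stokes equations truncated to finitely many Fourier modes}
\author{Claude}
\date{Autonomous unpublished manuscript}

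\begin{abstract}
Nearby turbulent flows are observed to separate exponentially fast. Bedrossian and Punshon-Smith proved this, with computer assistance, for Galerkin truncations of the 2D stochastic Navier-Stokes equations with cutoff at least $392$ and small viscosity. In this paper, we settle the 3D problem. For every cubic truncation, every spherical truncation of radius at least $\sqrt3$, and noise which may act on only three pairs of frequencies, the top Lyapunov exponent is positive when the viscosity $\nu$ is small. It is in fact at least $\nu^{1-\delta}$ for some $\delta>0$, a rate which also improves the 2D result. The proof needs no computer, and rests on the extremal frequency argument by which Kishimoto and Yoneda classified finite-mode Euler flows. We also treat rotating fluids.
\end{abstract}

\maketitle

\section{Introduction}

Direct numerical simulations of three-dimensional turbulence \cite{BM,BH} show that the distance between two nearby velocity fields grows exponentially in time, at a rate which increases with the Reynolds number, as Ruelle \cite{Ru} had anticipated. The system integrated in such simulations is a forced Navier-Stokes equation truncated to finitely many Fourier modes. This leads to the following question:

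\begin{quotation}
\begin{center}
``Does the truncated 3D Navier-Stokes system have a positive Lyapunov exponent when the viscosity is small?''
\end{center}
\end{quotation}

For deterministic forces the question seems out of reach. For white-in-time forces, uniqueness of the stationary measure was proved by E-Mattingly \cite{EM} in 2D and by Romito \cite{Ro} in 3D. Viscosity contracts phase volume, so the classical criteria of Furstenberg type \cite{Fu,Le,Ba} do not decide the sign of the exponent. This difficulty was overcome by Bedrossian-Blumenthal-Punshon-Smith \cite{BBP}, who reduced positivity at small viscosity to the nondegeneracy of a matrix Lie algebra and checked that condition for the Lorenz 96 model. Bedrossian-Punshon-Smith \cite{BP} then checked it for the 2D Navier-Stokes truncations. To our knowledge, the 3D case has remained open. Moreover, the argument of \cite{BBP} goes by compactness and gives no rate (see the discussion in \cite{ICM}), so there is a second question:

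\begin{quotation}
\begin{center}
``Is the exponent larger than the viscous rate by a power of the Reynolds number?''
\end{center}
\end{quotation}

In this paper, we answer both questions affirmatively for random forces. Let us formulate the problem.

We work on an arbitrary flat three-dimensional torus. Fix a basis of its lattice of frequencies, and denote a frequency $k$ by its integer coordinates $(k^1,k^2,k^3)$ in this basis. The symbols $|k|$, $\cdot$ and $\times$ always refer to the Euclidean structure of physical space.

\begin{defn}\label{def:S}
(i) A set $S$ of frequencies is \emph{admissible} if it contains $(1,1,1)$ and has the form $S=\{k:0<\|(k^1,k^2,k^3)\|\le N\}$, where $\|\cdot\|$ is a norm invariant under permutations and sign changes of the coordinates.

(ii) Let $\cH$ be the space of real divergence-free fields with Fourier support in $S$, and $\Pi$ the $L^2$-orthogonal projection onto $\cH$. For $u,w\in\cH$ we put
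\[
B(u,w):=-\tfrac12\Pi\big[(u\cdot\nabla)w+(w\cdot\nabla)u\big],\qquad L_uw:=2B(u,w).
\]

(iii) Fields $f_1,\dots,f_\ell\in\cH$ are \emph{generating} if no proper subspace of $\cH$ contains them and is closed under $B$.
\end{defn}

Cubes with $N\ge1$ and balls with $N\ge\sqrt3$ are admissible. Condition (iii) is the usual bracket condition for hypoellipticity. It holds, for instance, when the span of the $f_j$ contains all the fields with frequencies $\pm(1,0,0)$, $\pm(0,1,0)$, $\pm(0,0,1)$; see \cite{Ro} or Proposition~\ref{prop:irr}\,(ii). The truncated stochastic Navier-Stokes system is
\begin{equation}\label{NS}
du=\big(B(u,u)+\nu\Delta u\big)\,dt+\sum_{j=1}^\ell f_j\,dW^j,\qquad u\in\cH,
\end{equation}
where the $W^j$ are independent standard Brownian motions. We write $\Phi^t$ for its solution map and $\la(\nu)$ for its top Lyapunov exponent.

Let us recall the result for the two-dimensional analogue of \eqref{NS}.

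\begin{thm}[\cite{BP}]\label{thm:2D}
On a rectangular 2D torus, consider the truncation $\max(|k^1|,|k^2|)\le N$ with $N\ge392$ and hypoelliptic additive noise. Then $\la(\nu)/\nu\to\infty$ as $\nu\to0$.
\end{thm}

Its proof has three steps.
\begin{itemize}
\item[Step 1:] The operators $L_u$ generate the Lie algebra of all traceless matrices. In 2D each frequency carries one scalar amplitude, so commutators of opposite modes are diagonal. The required distinctness properties of their entries are verified by computer algebra.
\item[Step 2:] The ratio $\la(\nu)/\nu$ controls a Fisher information, and hence a fractional Sobolev norm, of the stationary density of the solution together with a tangent direction \cite{BBP}.
\item[Step 3:] If this ratio stayed bounded, compactness would give an invariant density for the corresponding inviscid dynamics. The shear between energy shells rules this out \cite{BBP}.
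\end{itemize}
In 3D each frequency carries two polarizations, and the diagonal matrices of Step~1 become block diagonal. We take a different route. Our main result is the following.

\begin{thm}\label{thm:main}
Let $S$ be admissible and let $f_1,\dots,f_\ell$ be generating. For every $\nu>0$, the system \eqref{NS} has a unique stationary probability measure, and there is a number $\la(\nu)$ such that, for every $u_0\in\cH$,
\[
\lim_{t\to\infty}\frac1t\log\|D\Phi^t(u_0)\|=\la(\nu)\qquad\text{almost surely}.
\]
Moreover, there exist $\delta,\nu_0>0$ such that
\[
\la(\nu)\ge\nu^{1-\delta}\qquad\text{for all }0<\nu\le\nu_0 .
\]
\end{thm}

The algebraic part of the proof is the next statement.

\begin{thm}\label{thm:Lie}
If $S$ is admissible, then the operators $L_u$, $u\in\cH$, generate the Lie algebra $\mathfrak{sl}(\cH)$.
\end{thm}

\begin{rem}
The constants $\delta$ and $\nu_0$ depend on the torus, the truncation and the noise. We claim nothing about the limit $N\to\infty$, and we do not expect the rate to be sharp.
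\end{rem}

\begin{rem}
The rate comes from Theorem~\ref{thm:gen}, which concerns general quadratic systems preserving energy and volume. It therefore also strengthens Theorem~\ref{thm:2D}; see Remark~\ref{rem:other}. Power laws are known for small random perturbations of planar Hamiltonian systems \cite{BG}, where the unperturbed motion is explicit. No description of the inviscid trajectories is available in our setting.
\end{rem}

Let us comment on the proofs. Kishimoto-Yoneda \cite{KY}, extending the 2D argument of Elgindi-Hu-\v Sver\'ak \cite{EHS}, classified the 3D Euler flows with finitely many modes by means of \emph{simply interacting pairs}. These are pairs of frequencies, found on the boundary of the convex hull of the Fourier support, whose sum cannot be obtained in any other way. We apply their idea to the truncation set and to the operators $L_u$. The commutator of the operators attached to such a pair $p,q$ vanishes at all frequencies except $-p$ and $-q$. The two-mode formula of \cite{KY}, recalled in Section~\ref{sec:triad}, then shows that a combination of two such commutators has rank one. Here the second polarization is an advantage. Theorem~\ref{thm:Lie} is deduced from this in Section~\ref{sec:Lie}.

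In Section~\ref{sec:rate} we prove the lower bound. We take from \cite{BBP} the plan of setting the regularity of the stationary density against the shear between energy shells, and from \cite{Fu,Le,Ba} the entropy inequality. The new point is to follow the shear along the \emph{random} flow for a polynomially long time, which makes compactness unnecessary. Finally, Section~\ref{sec:rot} completes the proof and includes the Coriolis force.

\section{Interaction within a triad}\label{sec:triad}

In this section, we collect the properties of triads that will be needed. The complexification of $\cH$ is
\[
V=\bigoplus_{k\in S}V_k,\qquad V_k:=\{ae^{ik\cdot x}:a\in\mathbb{C}^3,\ a\cdot k=0\}.
\]
We set $V_k=0$ for $k\notin S$, and in particular $V_0=0$. Extend $B$ bilinearly and put $u\circ w:=T(u)w:=iL_uw$. The product $\circ$ is commutative, and $V_p\circ V_k\subset V_{p+k}$. If $p+k\in S$, then
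\begin{equation}\label{product}
(ae^{ip\cdot x})\circ(ce^{ik\cdot x})=P_{p+k}\big[(a\cdot k)c+(c\cdot p)a\big]e^{i(p+k)\cdot x},
\end{equation}
where $P_l$ is the orthogonal projection onto $l^\perp$. Since $0\notin S$, every $L_u$ has trace zero.

Given a plane through the origin with unit normal $e$, we write, for frequencies $p,k$ in this plane,
\[
\hh_k:=(e\times k)e^{ik\cdot x},\qquad \vv_k:=e\,e^{ik\cdot x},\qquad p\wedge k:=(p\times k)\cdot e .
\]
The horizontal mode $\hh_k$ and the vertical mode $\vv_k$ form a basis of $V_k$. The identities below are those of \cite[Lemma~2.1]{KY} in a different normalization.

\begin{lem}\label{lem:two}
Let $p,k\in S$ be linearly independent, with $p+k\in S$. With respect to the plane that they span,
\begin{equation}\label{two}
\begin{gathered}
\hh_p\circ\hh_k=(p\wedge k)\frac{|k|^2-|p|^2}{|p+k|^2}\,\hh_{p+k},\\
\hh_p\circ\vv_k=(p\wedge k)\,\vv_{p+k},\qquad \vv_p\circ\vv_k=0 .
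\end{gathered}
\end{equation}
In particular, $\vv_{p+k}\in V_p\circ w$ for every nonzero $w\in V_k$.
\end{lem}

\begin{proof}
We have $(e\times p)\cdot k=p\wedge k$. Hence the bracket in \eqref{product} equals $(p\wedge k)\,e\times(k-p)$, $(p\wedge k)e$ and $0$ in the three cases, and projecting gives \eqref{two}. Let $w=\alpha\hh_k+\beta\vv_k$. If $\alpha\ne0$, then $\vv_p\circ w$ is a nonzero multiple of $\vv_{p+k}$. If $\alpha=0$, then $\hh_p\circ w$ is such a multiple.
\end{proof}

We call $k,l\in S$ \emph{adjacent} if they are linearly independent and $k-l\in S$. We order the frequencies lexicographically by their coordinates; this order is compatible with addition. We also put $\varrho(k):=(k^1)^2+(k^2)^2+(k^3)^2$.

\begin{lem}\label{lem:S}
Let $S$ be admissible.
\begin{enumerate}
\item[(i)] Every $k\in S$ is adjacent to some $l,l'$ such that $k,l,l'$ are linearly independent. If $\varrho(k)\ge2$, we can take $\varrho(l),\varrho(l')<\varrho(k)$. If $\varrho(k)\ge3$, we can also take $\varrho(k-l),\varrho(k-l')<\varrho(k)$.
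\item[(ii)] The adjacency graph on $S$ is connected.
\item[(iii)] The largest element $p$ and the second largest element $q$ of $S$ are adjacent. For $k,k'\in S$, the relation $k+k'=p+q$ implies $\{k,k'\}=\{p,q\}$, and $k+k'=2p$ implies $k=k'=p$.
\end{enumerate}
\end{lem}

\begin{proof}
By convexity and symmetry, $S\cup\{0\}$ is stable under decreasing the absolute value of a coordinate. Also, if $(a,b,0)\in S$ with $a\ge1$, then $(a-1,b,1)\in S$, because this point lies between $(a,b,0)$ and $(0,b,a)$.

(i) We may assume $k=(a,b,c)$ with $a\ge b\ge c\ge0$. The following choices have the required properties:
\[
\begin{array}{l|cc}
 &l&l'\\ \hline
k=(1,0,0)&(0,1,0)&(0,0,1)\\
k=(1,1,0)&(1,0,0)&(0,0,1)\\
c\ge1&(1,0,0)&(0,1,0)\\
a\ge2,\ b\ge1,\ c=0&(1,0,0)&(1,0,-1)\\
a\ge2,\ b=c=0&(1,-1,0)&(1,0,-1).
\end{array}
\]

(ii) By (i), every frequency is connected to one of the six with $\varrho=1$. Any two of these that are not parallel are adjacent.

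(iii) Write $p=(a,b,c)$, so that $a\ge1$ and $b,c\ge0$. If $c\ge1$, then $q=(a,b,c-1)$ and $p-q=(0,0,1)$. If $c=0<b$, then $q=(a,b-1,c')$ for some $c'$, and $p-q=(0,1,-c')$. If $b=c=0$, then $a\ge2$ and $(a-1,1,0)\in S$, so $q=(a-1,b',c')$ with $b'\ge1$, and $p-q=(1,-b',-c')$. In all three cases $p,q$ are independent. Moreover, after a permutation, the coordinates of $p-q$ are bounded in absolute value by those of $q$. Thus $p-q\in S$.

If neither $k$ nor $k'$ equals $p$, then $k+k'\le2q<p+q$. This proves the first implication, and the second follows from the maximality of $p$.
\end{proof}

\begin{prop}\label{prop:irr}
Let $S$ be admissible.
\begin{enumerate}
\item[(i)] The only subspaces of $V$ invariant under all $T(u)$, $u\in V$, are $0$ and $V$.
\item[(ii)] The six spaces $V_k$ with $\varrho(k)=1$ generate the algebra $(V,\circ)$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) Let $Y\ne0$ be invariant. Let $Y_k\subset V_k$ consist of the $k$-th Fourier components of those elements of $Y$ which have no frequency larger than $k$. Then $\sum_k\dim Y_k=\dim Y$. Since the order is compatible with addition, $V_p\circ Y_k\subset Y_{p+k}$.

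If $Y_l\ne0$ and $k$ is adjacent to $l$, Lemma~\ref{lem:two} shows that $Y_k$ contains the mode vertical to the plane of $k$ and $l$. By connectedness, all the $Y_l$ are nonzero. By Lemma~\ref{lem:S}\,(i), each $Y_k$ then contains the vertical modes of two different planes. Hence $Y_k=V_k$ for all $k$, and $Y=V$.

(ii) Let $Y$ be the generated subalgebra. We apply Lemma~\ref{lem:two} repeatedly. First, $Y$ contains, at each frequency with $\varrho=2$, the mode vertical to its coordinate plane. The decompositions $(1,1,1)=(1,1,0)+(0,0,1)=(1,0,1)+(0,1,0)$ lie in different planes, so $V_{(1,1,1)}\subset Y$. The same holds at the other frequencies with $\varrho=3$. The decomposition $(1,1,0)=(1,1,-1)+(0,0,1)$ and its analogues now supply a second mode at each frequency with $\varrho=2$. Lemma~\ref{lem:S}\,(i) and induction on $\varrho$ give the rest.
\end{proof}

\section{Characterization of the Lie algebra}\label{sec:Lie}

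In this section, we prove Theorem~\ref{thm:Lie}. Let $\g\subset\mathfrak{sl}(V)$ be the complex Lie algebra generated by the $T(u)$. It is the complexification of the algebra in the theorem, so it suffices to show that $\g=\mathfrak{sl}(V)$.

We say that an operator has \emph{degree} $l$ if it maps each $V_k$ into $V_{k+l}$. Since $\g$ is spanned by such operators, it contains the component of each degree of each of its elements. For $y\in V$ and $\eta\in V^*$, we write $y\otimes\eta$ for the operator $w\mapsto\eta(w)y$.

Let $p,q$ be as in Lemma~\ref{lem:S}\,(iii), and define horizontal and vertical modes with respect to their plane. Let $\xi\in V^*$ be the functional which equals $1$ on $\hh_{-p}$ and vanishes on $\vv_{-p}$ and on all $V_k$ with $k\ne-p$.

\begin{prop}\label{prop:rankone}
The operator $\vv_q\otimes\xi$ belongs to $\g$.
\end{prop}

\begin{proof}
Consider
\[
X:=[T(\vv_p),T(\hh_q)],\qquad X':=[T(\vv_q),T(\hh_p)].
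\]
Both have degree $p+q$. They can be nonzero on $V_k$ only if $-k$ and $k+p+q$ belong to $S$. These two frequencies add up to $p+q$, so Lemma~\ref{lem:S}\,(iii) forces $k=-p$ or $k=-q$.

Put $r:=q-p\in S$, $\sigma:=p\wedge q\ne0$ and $\theta:=(|q|^2-|p|^2)/|r|^2\in\R$. Since $V_0=0$, we have $X=T(\vv_p)T(\hh_q)$ on $V_{-p}$ and $X=-T(\hh_q)T(\vv_p)$ on $V_{-q}$. By \eqref{two}, $X\vv_{-p}=X\vv_{-q}=0$ and
\[
X\hh_{-p}=\vv_p\circ(-\sigma\theta\,\hh_r)=\sigma^2\theta\,\vv_q,\qquad
X\hh_{-q}=-\hh_q\circ(\sigma\vv_{-r})=\sigma^2\vv_p .
\]
Exchanging $p$ and $q$ in this computation, we get $X'\vv_{-p}=X'\vv_{-q}=0$ and
\[
X'\hh_{-p}=\sigma^2\vv_q,\qquad X'\hh_{-q}=-\sigma^2\theta\,\vv_p .
\]
Therefore $\theta X+X'=\sigma^2(1+\theta^2)\,\vv_q\otimes\xi$.
\end{proof}

By a theorem going back to Cartan, an irreducible subalgebra of $\mathfrak{sl}(V)$ containing an operator of rank one is $\mathfrak{sl}(V)$ or a symplectic algebra; see \cite{GQS}. We give a direct argument, in which the extremal frequency $p$ excludes the second possibility. It uses a standard fact of linear algebra.

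\begin{lem}\label{lem:clique}
Suppose that any two members of a family of $m$-dimensional subspaces meet in dimension at least $m-1$. Then either all members contain a common subspace of dimension $m-1$, or their sum has dimension at most $m+1$.
\end{lem}

\begin{proof}
We may assume that there are two distinct members. Let $I$ be their intersection and $\Sigma$ their sum. A member not containing $I$ meets them in two different hyperplanes of itself, and so lies in $\Sigma$. Suppose that a member $Y$ does not contain $I$ and a member $Y'$ does not lie in $\Sigma$. Then $Y\subset\Sigma$ and $Y'\cap\Sigma=I$. Hence $Y\cap Y'=Y\cap I$ has dimension at most $m-2$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Lie}]
Let $G\subset GL(V)$ be the connected Lie group with Lie algebra $\g$. By Proposition~\ref{prop:irr}, it acts irreducibly on $V$ and on $V^*$. For $y\ne0$ put
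\[
\Xi(y):=\{\eta\in V^*:y\otimes\eta\in\g\}.
\]
This space annihilates $y$, because $\g$ consists of traceless operators. Also $\Xi(\gamma y)=\Xi(y)\gamma^{-1}$ for $\gamma\in G$. Let $y_0:=\vv_q$ and $m:=\dim\Xi(y_0)$. The identity $[y_0\otimes\xi,y\otimes\eta]=\xi(y)\,y_0\otimes\eta-\eta(y_0)\,y\otimes\xi$ shows that
\begin{equation}\label{transfer}
\eta\in\Xi(y),\quad\xi(y)\ne0,\quad\eta(y_0)=0\qquad\Longrightarrow\qquad\eta\in\Xi(y_0).
\end{equation}

We first claim that $m\ge2$. By irreducibility, neither of the analytic maps $\gamma\mapsto\xi(\gamma y_0)$ and $\gamma\mapsto(\xi\gamma^{-1})|_{V_p}$ vanishes identically on $G$. Choose $\gamma$ at which both are nonzero, and put $y:=\gamma y_0$ and $\eta:=\xi\gamma^{-1}$. By Lemma~\ref{lem:S}\,(iii), the component of degree $-2p$ of $y\otimes\eta\in\g$ is $y_{-p}\otimes\eta_p$. Here $y_{-p}$ is the component of $y$ in $V_{-p}$, and $\eta_p\ne0$ is the composition of $\eta$ with the projection onto $V_p$. Now $\xi(y_{-p})=\xi(y)\ne0$, while $\eta_p(y_0)=0$ because $q\ne p$. By \eqref{transfer}, $\eta_p\in\Xi(y_0)$. Since $\eta_p$ and $\xi$ are independent, the claim follows.

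Next, \eqref{transfer} gives $\dim\big(\Xi(y_0)\cap\Xi(\gamma y_0)\big)\ge m-1$ whenever $\xi(\gamma y_0)\ne0$. Such $\gamma$ are dense in $G$, and the inequality is a closed condition, so it holds for all $\gamma$. Thus Lemma~\ref{lem:clique} applies to the family $\{\Xi(y):y\in Gy_0\}$. The intersection and the sum of this family are $G$-invariant, so they equal $0$ and $V^*$, respectively. As $m\ge2$, we conclude that $m\ge\dim V-1$.

Hence $\Xi(y)$ is the whole annihilator of $y$ for every $y\in Gy_0$. In a basis of $V$ chosen from this orbit, $\g$ contains all off-diagonal elementary matrices. These generate $\mathfrak{sl}(V)$.
\end{proof}

\section{A power lower bound for the exponent}\label{sec:rate}

In this section, we consider a general system on $\R^n$, $n\ge2$. Let $B$ be a symmetric bilinear map, and put $F(x):=B(x,x)$ and $L_x:=2B(x,\cdot)=DF(x)$. We assume that $x\cdot F(x)=0$ and $\tr L_x=0$ for all $x$. Let $A$ be symmetric and positive definite, let $\Theta$ be skew-symmetric, and consider
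\begin{equation}\label{SDE}
dx=\big(F(x)+M_\ep x\big)\,dt+\sqrt\ep\sum_{j=1}^\ell f_j\,dW^j,\qquad M_\ep:=\ep^{1/3}\Theta-\ep A .
\end{equation}
Our hypotheses are:
\begin{itemize}
\item[(H1)] No proper subspace of $\R^n$ contains all $f_j$ and is closed under $B$.
\item[(H2)] The matrices $L_x$ generate $\mathfrak{sl}(n,\R)$.
\end{itemize}

\begin{thm}\label{thm:gen}
Assume (H1) and (H2). For every $\ep>0$, \eqref{SDE} has a unique stationary probability measure $\mu$. There is a number $\la_\ep$ such that its flow $\varphi^t$ satisfies $t^{-1}\log\|D\varphi^t(x)\|\to\la_\ep$ almost surely, for every $x$. Moreover, there is $\alpha>0$ such that $\la_\ep\ge\ep^{1-\alpha}$ for all sufficiently small $\ep$.
\end{thm}

We use H\"ormander's theorem \cite{Ho,IK} in the following form. Consider a non-explosive diffusion with smooth coefficients. Let $\mathfrak a$ be the smallest Lie algebra of vector fields which contains the noise fields and is stable under brackets with the drift. If $\mathfrak a$ spans every tangent space, then the diffusion is strong Feller and its stationary measures have smooth densities.

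\begin{proof}[Proof of the first two assertions]
After subtracting $\sqrt\ep\sum f_jW^j$, \eqref{SDE} becomes an ordinary differential equation for each path. Since $x\cdot F(x)=0$, its solutions do not explode in either direction of time. Hence $\varphi^t$ is a smooth diffeomorphism of $\R^n$. Put $x_t:=\varphi^t(x_0)$ and $J_t:=D\varphi^t(x_0)$. Then
\begin{gather}
\dot J_t=(L_{x_t}+M_\ep)J_t,\qquad\det J_t=e^{-\ep t\tr A},\label{J}\\
d|x_t|^2=\ep\Big(\sum_j|f_j|^2-2x_t\cdot Ax_t\Big)dt+2\sqrt\ep\sum_jx_t\cdot f_j\,dW^j.\label{energy}
\end{gather}
By \eqref{energy}, the time averages of the transition probabilities are tight. This gives a stationary measure $\mu$ with $\int|x|^2d\mu$ bounded independently of $\ep$.

For constant vector fields $c,c'$, the bracket of $c$ with the drift is $L_cx+M_\ep c$, and a further bracket with $c'$ gives $2B(c,c')$. By (H1), $\mathfrak a$ contains all constant fields. It therefore contains all the fields $L_cx$, and (H2) yields
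\begin{equation}\label{affine}
\text{$\mathfrak a$ contains every divergence-free affine vector field.}
\end{equation}
This also holds for $\ep=0$. For $\ep>0$ the process is strong Feller, so distinct ergodic stationary measures have disjoint supports. Every such support contains $0$, because the unforced solutions tend to $0$ and the noise stays small on a given time interval with positive probability. Thus $\mu$ is unique.

Let $x_0$ have law $\mu$ and be independent of the noise. By \eqref{J} and Kingman's subadditive ergodic theorem, $t^{-1}\log\|J_t\|$ converges to a constant $\la_\ep$, almost surely and in $L^1$. The probability of this convergence, as a function of the starting point, is invariant under the Markov semigroup and hence continuous. The time averages of the transition probabilities from any point converge weakly to $\mu$, so this function is identically $1$.
\end{proof}

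We turn to the lower bound. From now on $\ep\le1$, and the constants $c,C>0$ do not depend on $\ep$. Let $Z:=\R^n\times\mathbb S^{n-1}$, with Lebesgue measure times normalized surface measure. The flow lifts to $Z$ by
\begin{equation}\label{lift}
\psi^t(x_0,v):=\Big(x_t,\frac{J_tv}{|J_tv|}\Big),\qquad\Jac\psi^t(x_0,v)=\frac{(\det J_t)^2}{|J_tv|^n}.
\end{equation}
Lifting vector fields preserves brackets, and the lifts of the fields in \eqref{affine} span every tangent space of $Z$. Since the fibre is compact, the lifted diffusion has a stationary measure with marginal $\mu$, and this measure has a smooth density $\rho$. We fix one such density and put $g:=\sqrt\rho$, a unit vector of $L^2(Z)$.

A diffeomorphism $\psi$ of $Z$ defines a unitary operator $U_\psi\chi:=(\chi\circ\psi)(\Jac\psi)^{1/2}$. We set
\[
\df(\psi):=\|U_\psi g-g\|_{L^2}.
\]
Then $\df(\psi^{-1})=\df(\psi)$ and $\df(\psi\circ\psi')\le\df(\psi)+\df(\psi')$. Let $\tau_j^s(x,v):=(x+sf_j,v)$, and put
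\[
\kappa:=n\la_\ep+2\ep\tr A,\qquad K:=\max(4,\kappa/\ep)^{1/2}.
\]
Our aim is to show that $K$ exceeds a negative power of $\ep$. We prepare three lemmas. The first is a form of Baxendale's entropy inequality \cite{Ba} and of its infinitesimal version in \cite{BBP}.

\begin{lem}\label{lem:entropy}
For $t\ge0$ and $s\in\R$, we have $\E\,\df(\psi^t)^2\le K^2\ep t$ and $\df(\tau_j^s)\le K|s|$.
\end{lem}

\begin{proof}
Let $z_0=(x_0,v_0)$ have density $\rho$ and be independent of the noise. Put $z_t:=\psi^t(z_0)$ and $Y:=\rho(z_t)\Jac\psi^t(z_0)/\rho(z_0)$. Then $\E Y\le1$, and $\log\Jac\psi^t(z_0)$ is integrable by \eqref{J}. Hence $\log\rho(z_t)-\log\rho(z_0)$ has an integrable positive part. Its two terms are finite and have the same law. Truncating both at $\pm m$ and letting $m\to\infty$, we see by monotone convergence of the positive and negative parts that the difference has mean zero. Since $2-2\sqrt Y\le-\log Y$,
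\[
\E\,\df(\psi^t)^2=2-2\E\sqrt Y\le-\E\log\Jac\psi^t(z_0)=n\,\E\log|J_tv_0|+2\ep t\tr A .
\]
By stationarity, $\E\log|J_tv_0|$ is linear in $t$. It is at most $\E\log\|J_t\|=\la_\ep t+o(t)$ as $t\to\infty$, and hence at most $\la_\ep t$. Thus $\E\,\df(\psi^t)^2\le\kappa t$.

Let $\chi\in C_c^\infty(Z)$ be real. For each path, as $t\to0$,
\[
\langle g,U_{\psi^t}\chi-\chi\rangle=\sqrt\ep\sum_jW^j_t\,\langle g,f_j\cdot\nabla_x\chi\rangle+O(t+|W_t|^2).
\]
The left-hand side is at most $\df(\psi^t)\|\chi\|_{L^2}$ in absolute value. After division by $\sqrt t$, the right-hand side converges in law to a Gaussian variable. Fatou's lemma gives $\ep\sum_j\langle g,f_j\cdot\nabla_x\chi\rangle^2\le\kappa\|\chi\|_{L^2}^2$. Therefore $\|f_j\cdot\nabla_xg\|_{L^2}\le K$, which implies the second estimate.
\end{proof}

The next lemma takes the place of the hypoelliptic estimate of \cite{BBP}. We write $Z_R:=\{(x,v)\in Z:|x|\le R\}$.

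\begin{lem}\label{lem:bound}
For each $R>0$ there is $a\ge1$, independent of $\ep$, such that
\[
\|(g-h^{-a})_+\|_{L^2(Z_R)}\le aKh\qquad\text{whenever }0<h\le1/a\text{ and }\ep\le h^a .
\]
\end{lem}

\begin{proof}
The assertion persists when $a$ is increased. By compactness, it suffices to prove it on a neighborhood of a given point $z_*\in Z$.

Let $\Psi^t$ be the lifted flow for $\ep=0$; it is real analytic. For $t\in[0,1]$, let $X_{t,j}$ be the vector field with flow $s\mapsto\Psi^{-t}\circ\tau_j^s\circ\Psi^t$. Its $t$-derivatives at $t=0$ are the lifts of the fields $(\operatorname{ad}F)^kf_j$, which generate $\mathfrak a$. A covector annihilating all iterated brackets of the $X_{t,j}$ also annihilates their derivatives in the time parameters. So \eqref{affine} shows that the Lie algebra generated by the $X_{t,j}$ spans every tangent space.

Put $d:=2n-1$. As in \cite{Kr}, we can choose fields $X_i=X_{t_i,j_i}$, $1\le i\le d$, such that
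\[
\Gamma(s,z):=e^{s_dX_d}\circ\cdots\circ e^{s_1X_1}(z)
\]
has rank $d$ in $s\in\R^d$ at some point $(s,z_*)$. Indeed, if a composition of $i<d$ flows has rank $i$ somewhere, its image contains an $i$-dimensional submanifold. Some field of the family is not everywhere tangent to this submanifold, and appending its flow raises the rank.

The Jacobian determinant $D(s,z)$ of $\Gamma$ in $s$ is analytic. Hence some $s$-derivative of $D$, of order $m$ say, is nonzero at $(0,z_*)$. It is then nonzero at $(0,z)$ for all $z$ in a compact neighborhood $\mathcal U$ of $z_*$. By compactness, a polynomial of degree at most $m$ is, in absolute value, at least a fixed multiple of its largest coefficient on at least half of $[-1,1]^d$. We apply this to the Taylor polynomial of $s\mapsto D(hs,z)$, whose remainder is $O(h^{m+1})$. For small $h$ and $z\in\mathcal U$, we obtain
\begin{equation}\label{good}
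|D(s,z)|\ge ch^m\quad\text{on a set }G_z\subset Q:=[-h,h]^d\text{ with }|G_z|\ge\tfrac12|Q|.
\end{equation}

We now replace $\Psi^{t_i}$ by a sample of the random flow. By Lemma~\ref{lem:entropy}, $\df(\psi^{t_i})\le2K\sqrt\ep$ with probability at least $3/4$. Also $\sup_{t\le1}|W_t|\le C$ with probability at least $3/4$. Fix a sample $\psi_i$ of $\psi^{t_i}$ with both properties. By Gronwall's inequality, $\psi_i^{\pm1}$ differs from $\Psi^{\pm t_i}$ by $O(\ep^{1/3})$ in $C^2$ on each compact set. Define $\widetilde\Gamma$ like $\Gamma$, with $\psi_i^{-1}\circ\tau_{j_i}^{s_i}\circ\psi_i$ in place of $e^{s_iX_i}$, and put $g_s:=U_{\widetilde\Gamma(s,\cdot)}g$. For $a\ge2$ we have
\begin{equation}\label{close}
\|g_s-g\|_{L^2}\le d\,(Kh+4K\sqrt\ep)\le CKh,\qquad s\in Q .
\end{equation}

The map $\widetilde\Gamma$ is bounded in $C^2$ on $Q\times\mathcal U$. If $a$ is large, its Jacobian in $s$ satisfies \eqref{good} with $c/2$ in place of $c$. Taylor's formula then shows that two distinct points of $G_z$ with the same image under $\widetilde\Gamma(\cdot,z)$ are at distance at least $ch^m$. This map is therefore at most $Ch^{-md}$-to-one on $G_z$. By the area formula and $\|g\|_{L^2}=1$,
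\[
\int_{G_z}g_s(z)^2\,ds\le Ch^{-md-m},\qquad z\in\mathcal U .
\]
So, for large $a$, the mean of $g_s(z)$ over $s\in G_z$ is at most $h^{-a}$. Consequently
\[
(g(z)-h^{-a})_+\le\frac2{|Q|}\int_Q|g(z)-g_s(z)|\,ds,\qquad z\in\mathcal U .
\]
Taking the $L^2$ norm and using \eqref{close}, we obtain the claim.
\end{proof}

We deduce that, if $K$ is not too large, then $J_t$ is unlikely to be large, even for large $t$.

\begin{lem}\label{lem:tail}
Let $x_0$ have law $\mu$ and be independent of the noise. For each $R>0$ there is $b\ge1$, independent of $\ep$, such that
\[
\PP\big(|x_0|\le R,\ |x_t|\le R,\ \|J_t\|\ge h^{-b}\big)+\PP\big(|x_t|\le R,\ |F(x_t)|\le h^b\big)\le bKh
\]
whenever $0<h\le1/b$, $\ep\le h^b$ and $0\le\ep t\le h^2$.
\end{lem}

\begin{proof}
We first note that a matrix $J$ with $\frac12\le\det J\le1$ and $\|J\|\ge1$ satisfies
\begin{equation}\label{sphere}
\int_{\mathbb S^{n-1}}|Jv|^{-n/2}\,dv\le C\|J\|^{-1/4}.
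\end{equation}
Indeed, the set $\{|Jv|\le\|J\|^{1/2}\}$ lies within distance $\|J\|^{-1/2}$ of a hyperplane, so it has measure at most $C\|J\|^{-1/2}$. On this set we use the Cauchy-Schwarz inequality and $\int|Jv|^{-n}dv=1/\det J$. On its complement the integrand is at most $\|J\|^{-n/4}$. For large $b$, \eqref{J} ensures that $\frac12\le\det J_t\le1$.

Let $a$ be as in Lemma~\ref{lem:bound}, and put $\bar g:=\min(g,h^{-a})$. For a fixed path, let $\mathcal E\subset Z$ be the set of $(x_0,v)$ for which the first event occurs. Both $\mathcal E$ and $\psi^t(\mathcal E)$ lie in $Z_R$. By Lemma~\ref{lem:bound}, \eqref{lift} and \eqref{sphere},
\begin{align*}
\int_{\mathcal E}g^2&\le\df(\psi^t)+\int_{\mathcal E}g\,U_{\psi^t}g
\le\df(\psi^t)+2aKh+\int_{\mathcal E}\bar g\,U_{\psi^t}\bar g\\
&\le\df(\psi^t)+2aKh+Ch^{b/4-2a}.
\end{align*}
The expectation of the left-hand side is the first probability, and $\E\,\df(\psi^t)\le Kh$ by Lemma~\ref{lem:entropy}.

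By (H2), some component of $F$ is a nonzero quadratic form. Hence $\mathcal E':=Z_R\cap\{|F(x)|\le h^b\}$ has measure at most $Ch^{b/2}$. By stationarity, the second probability equals
\[
\|g\|_{L^2(\mathcal E')}^2\le\|g\|_{L^2(\mathcal E')}\le aKh+Ch^{b/4-a}.
\]
The constants $C$ do not depend on $b$, so any sufficiently large $b$ will do.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:gen}]
Let $x_0$ have law $\mu$ and be independent of the noise. By \eqref{energy}, $|x_t|^2+(1-\ep t)\sum_j|f_j|^2$ is a nonnegative supermartingale on $[0,1/\ep]$. We can thus fix $R$, independent of $\ep$, such that
\begin{equation}\label{stay}
\PP\Big(\sup_{t\le1/\ep}|x_t|>R\Big)\le\frac1{10}.
\end{equation}
Take $b$ from Lemma~\ref{lem:tail}, and set
\[
h_1:=\frac1{10bK},\qquad T:=\big\lceil(2R+2)h_1^{-2b}\big\rceil,\qquad h_2:=\frac{h_1}T .
\]
Suppose for contradiction that $K\le\ep^{-\alpha}$. The numbers $T$ and $1/h_2$ are bounded by fixed powers of $K$. Hence we can fix $\alpha>0$ so small that, for any fixed $C$ and all sufficiently small $\ep$, this assumption implies
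\begin{equation}\label{small}
\ep\le h_2^b,\qquad\ep T\le h_2^2,\qquad Ch_2^{-(n-1)b}\le\ep^{-1/6},\qquad C\ep^{1/6}T^2\le\frac1{10}.
\end{equation}

Apply Lemma~\ref{lem:tail} with $h=h_1$ at time $T$, and with $h=h_2$ at each of the times $1,\dots,T$. Together with \eqref{stay}, this shows that with probability at least $7/10$,
\begin{equation}\label{event}
\sup_{t\le T}|x_t|\le R,\quad\|J_T\|\le h_1^{-b},\quad|F(x_T)|\ge h_1^b,\quad\max_{k=1,\dots,T}\|J_k\|\le h_2^{-b}.
\end{equation}
On this event, \eqref{J} gives $\|J_t\|\le Ch_2^{-b}$ for all $t\le T$. Since $\|J_t^{-1}\|\le\|J_t\|^{n-1}/\det J_t$, \eqref{small} then gives $\|J_t^{-1}\|\le\ep^{-1/6}$ for all $t\le T$. In other words, the stopping time
\[
\sigma:=\inf\big\{t:|x_t|>R\ \text{ or }\ \|J_t^{-1}\|>\ep^{-1/6}\big\}
\]
is at least $T$ on the event \eqref{event}.

We now use the shear. Put $w_t:=x_t+tF(x_t)$. For $\ep=0$ this solves the linearized equation, because $L_xx=2F(x)$. For $\ep>0$, It\^o's formula and \eqref{J} give
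\begin{align*}
d(J_t^{-1}w_t)={}&J_t^{-1}\Big[(I+tL_{x_t})M_\ep x_t-M_\ep w_t+\ep t\sum_jF(f_j)\Big]dt\\
&+\sqrt\ep\sum_jJ_t^{-1}(I+tL_{x_t})f_j\,dW^j .
\end{align*}
Put $T':=\min(T,\sigma)$. By the It\^o isometry and \eqref{small},
\[
\E\,\big|J_{T'}^{-1}w_{T'}-x_0\big|\le C\ep^{-1/6}\big(\ep^{1/3}T^2+\ep^{1/2}T^{3/2}\big)\le\frac1{10}.
\]
So, with probability at least $6/10$, we have both \eqref{event} and $|J_T^{-1}w_T|\le R+1$. For such an outcome,
\[
(2R+2)h_1^{-b}-R\le Th_1^b-R\le|w_T|\le(R+1)h_1^{-b},
\]
which is impossible because $h_1\le1$.

Thus $K>\ep^{-\alpha}$ for all small $\ep$. By the definition of $K$, this means that $n\la_\ep>\ep^{1-2\alpha}-2\ep\tr A$ for small $\ep$. Hence $\la_\ep\ge\ep^{1-\alpha}$ once $\ep$ is small enough.
\end{proof}

\section{Navier-Stokes flows with and without rotation}\label{sec:rot}

We return to the fluid equations and allow a constant rotation vector $\Omega\in\R^3$:
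\begin{equation}\label{NSC}
du=\big(B(u,u)+\nu\Delta u-\Pi(\Omega\times u)\big)\,dt+\sum_{j=1}^\ell f_j\,dW^j .
\end{equation}
Theorem~\ref{thm:main} is the case $\Omega=0$ of the following result.

\begin{thm}\label{thm:rot}
Let $S$ be admissible, let $f_1,\dots,f_\ell$ be generating, and let $\Omega\in\R^3$. Then all the conclusions of Theorem~\ref{thm:main} hold for \eqref{NSC}.
\end{thm}

\begin{proof}
Identify $\cH$ with $\R^n$ by an $L^2$-orthonormal basis. Integration by parts gives $\langle u,B(u,u)\rangle=0$, and we saw in Section~\ref{sec:triad} that $\tr L_u=0$. The operator $A:=-\Delta$ is symmetric and positive definite on $\cH$, and $\Theta u:=-\Pi(\Omega\times u)$ is skew-symmetric. Hypothesis (H1) is the assumption on the noise, and (H2) is Theorem~\ref{thm:Lie}.

If $u$ solves \eqref{NSC}, then $x_t:=\nu^{1/2}u(\nu^{1/2}t)$ solves \eqref{SDE} with $\ep=\nu^{3/2}$ and the Brownian motions $\nu^{-1/4}W^j(\nu^{1/2}t)$. Theorem~\ref{thm:gen} applies and gives, for small $\nu$,
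\[
\la(\nu)=\nu^{-1/2}\la_\ep\ge\nu^{-1/2}\,\nu^{\frac32(1-\alpha)}=\nu^{1-\frac32\alpha}.
\]
This proves Theorem~\ref{thm:rot}, and with it Theorem~\ref{thm:main}, with $\delta=3\alpha/2$.
\end{proof}

\begin{rem}
The proof is unchanged if $-\Delta$ is replaced by any symmetric positive definite operator on $\cH$, such as a hyperviscosity.
\end{rem}

\begin{rem}\label{rem:other}
Hypothesis (H2) is verified in \cite{BP} for the 2D truncations of Theorem~\ref{thm:2D}. For noise satisfying (H1), Theorem~\ref{thm:gen} and the same rescaling therefore improve the conclusion $\la(\nu)/\nu\to\infty$ there to $\la(\nu)/\nu\ge\nu^{-\delta}$ for small $\nu$.
\end{rem}

\end{document}
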